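\documentclass[a4paper]{article}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newenvironment{proofof}[1]{\paragraph{Proof of #1.}}{\hfill$\square$\medskip}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ms}[1]{\langle #1\rangle}

\title{On the secondary term in the linear sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider how much can survive when a non-negative sequence satisfying $|A_d-X/d|\leq1$ is sifted by the primes below $z$.

Selberg's parity examples show that the linear sieve is optimal to first order. In 1972 he reported examples whose sifted sum is at least $2X/(\log X+O((\log\log X)^2))$, and he expected that the square could be removed. We replace $(\log\log X)^2$ by a constant, which is best possible. More generally, for every regular density of dimension one, we construct sequences that have no remainder at all up to level $D$ and attain the linear sieve functions $F$ and $f$ up to $O(1/\log D)$.

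Consequently, if the remainders are only known to be bounded, no sieve weights can give an unbounded secondary term in the Brun--Titchmarsh theorem, or lower the order $z^2$ of Iwaniec's bound in Jacobsthal's problem.
\end{abstract}

\section{Notation and basic definitions}\label{notation}

The letters $p$ and $q$ are reserved for primes. We fix a completely multiplicative function $g$ such that
\begin{equation}\label{density}
0\leq g(p)<1,\qquad g(p)\ll\frac1p,\qquad\sum_{p<x}g(p)=\log\log x+c_g+O\left(\frac{1}{\log^{13}x}\right).
\end{equation}
For instance, we may take $g(p)=1/p$, or $g(2)=0$ and $g(p)=1/(p-1)$ for $p>2$. All constants may depend on $g$.

A \emph{sequence} $\A=(a_n)_{n\geq1}$ is always non-negative and finitely supported. With $P(z)=\prod_{p<z}p$, we write
\[
A_d=\sum_{d|n}a_n,\qquad S(\A,z)=\sum_{(n,P(z))=1}a_n,\qquad V(z)=\prod_{p<z}(1-g(p)).
\]
The linear sieve functions $F_1=F$ and $F_0=f$ are the continuous functions on $[1,\infty)$ with $sF_1(s)=2e^\gamma$ and $F_0(s)=0$ for $s\leq2$, and $(sF_i(s))'=F_{1-i}(s-1)$ for $s>2$. Both are known to be $1+O(e^{-s})$. Hence their derivatives are $O(1/s)$, and
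\begin{equation}\label{lip}
F_i(s)-F_i(s')\ll|\log(s/s')|.
\end{equation}

We work on the group $\Gamma=\mathbb{R}\times\mathbb{Z}/2\mathbb{Z}$, with Lebesgue measure on each of its two lines. The coordinates of $(v,i)\in\Gamma$ are its \emph{size} and its \emph{parity}. \emph{Functions} on $\Gamma$ are Borel, locally bounded, and zero for all sufficiently negative $v$. \emph{Measures} are signed, locally finite, and supported on $v\geq0$. Thus a function can be convolved with a measure at every point, and convolution is associative.

A function supported on $v\geq0$ is also regarded as the density of a measure, and a density written in terms of $v$ alone has parity $0$. We denote by $\delta$ and $\tau$ the unit masses at $(0,0)$ and $(0,1)$, and by $\ms{\cdot}$ the total mass. We put $\exp(\alpha)=\sum_{k\geq0}\alpha^{*k}/k!$. The maps $\phi\mapsto\phi_\pm=\phi(\cdot,0)\pm\phi(\cdot,1)$ carry convolution on $\Gamma$ to convolution on $\mathbb{R}$. Finally, for a function $\phi$ and a measure $\alpha$, let
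\[
\|\phi\|_Z=\sup_{(v,i)\in\Gamma}|\phi(v,i)|e^{\max\{v,0\}/Z},\qquad[\alpha]_Z=\int e^{v/Z}\,d|\alpha|.
\]
Both quantities are non-increasing in $Z$, and we have $\|\phi*\alpha\|_Z\leq\|\phi\|_Z[\alpha]_Z$ and $[\alpha*\alpha']_Z\leq[\alpha]_Z[\alpha']_Z$.

\section{Introduction}\label{intro}

Let $X$ be large, and consider the sequences for which
\begin{equation}\label{bounded}
\left|A_d-\frac Xd\right|\leq1\quad\text{for every square-free }d.
\end{equation}
An interval of length $X$ is one of them, and \eqref{bounded} is all that a classical sieve argument uses about it. Let $S^+(X,z)$ and $S^-(X,z)$ be the supremum and the infimum of $S(\A,z)$ under \eqref{bounded}. These are the best bounds that any sieve can draw from that hypothesis.

The first order behaviour of $S^\pm$ is classical. Jurkat and Richert \cite{JR} proved upper and lower bounds in terms of $F$ and $f$. Selberg's examples, the integers with an odd or an even number of prime factors, show that these functions cannot be improved \cite{Se91}. On the side of the bounds, the second order has also been reached. Van Lint and Richert \cite{LR} obtained the Brun--Titchmarsh inequality in the form $2X/(\log X+c)$. Iwaniec \cite{Iw71,Iw78} reduced the error in the linear sieve to $O(1/\log X)$, and deduced that something survives as soon as $X/z^2$ exceeds a constant. By using more about intervals than \eqref{bounded}, the value of $c$ was raised to $5/6$ by Montgomery and Vaughan \cite{MV}, to $2.81$ by Selberg \cite[\S22]{Se91} and to $3.53$ by Ramar\'e and Schlage-Puchta \cite{RS}.

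The known examples do not match these bounds. Selberg \cite{Se72} (see the account in \cite[\S1]{Gr}) reported examples for the general sieve problem with
\[
S(\A,z)\geq\frac{2X}{\log X}\left(1-\frac{c(\log\log X)^2}{\log X}\right)
\]
when $z\geq X^{1/3}$, and he thought that $(\log\log X)^2$ could be lowered to $\log\log X$. Granville \cite{Gr} obtained comparable losses for true intervals, assuming that very strong Siegel zeros exist. To our knowledge, it has remained open whether \eqref{bounded} allows $c$ to tend to infinity, or $X/z^2$ to tend to zero.

We show that it allows neither. This follows from our main result, which holds for all densities \eqref{density} and is established in \S\ref{conclusion}.

\begin{theorem}\label{main}
Let $D$ be sufficiently large. There are two sequences $\A^{(0)}$ and $\A^{(1)}$ that satisfy, for square-free $d$,
\begin{equation}\label{exact}
A_d=g(d)\ \text{ if }d\leq D,\qquad A_d\ll g(d)\ \text{ if }d>D,
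\end{equation}
and such that, uniformly for $2\leq z\leq D$,
\begin{equation}\label{sifted}
S(\A^{(i)},z)=V(z)\left(F_i\left(\frac{\log D}{\log z}\right)+O\left(\frac1{\log D}\right)\right).
\end{equation}
Moreover, for some constant $C=C(g)$, there is a sequence $\A$ satisfying \eqref{exact} with $S(\A,C\sqrt D)=0$.
\end{theorem}

Since the remainders vanish, the theorem restricts all sieve weights $\lambda_d$ of level $D$, however large they are. Indeed, $\sum_d\lambda_dg(d)=\sum_na_n\sum_{d|n}\lambda_d$, so this main term is at least $S(\A^{(1)},z)$ for an upper bound sieve, and at most $S(\A^{(0)},z)$ for a lower bound sieve.

The remainders in the usual parity examples are sums of the Liouville function, which are unbounded. They would vanish if the logarithms of the primes had exactly the continuous density $dv/v$. In \S\ref{bounds} we give each prime $p$ a random size not exceeding $\log p$, so that the sizes have the slightly smaller density $v^{-1}-v^{-13}$. The missing part behaves like a supply of invisible prime factors, and these give the wrong parity to a positive proportion of the sequence. In \S\ref{construction} we transfer the offending mass, one scale at a time, to multiples of auxiliary primes, where the sieve removes it. Each transfer preserves positivity and every $A_d$ with $d\leq D$.

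Matching the primes with intervals for the measure $dv/v$ is a device found in Arratia's coupling \cite{Ar}. Sequences with prescribed parity behaviour were built from continuous models by Ford \cite{Fo} and by Ford and Maynard \cite{FM}, for questions concerning the first order.

In \S\ref{application} we deduce the following solution of the problem described above.

\begin{theorem}\label{limits}
There are absolute constants $C_1,c_2,C_2>0$ such that, for all large $X$,
\begin{equation}\label{BT}
\frac{2X}{\log X+C_1}\leq S^+(X,z)\leq\frac{2X}{\log X+0.47}\qquad\text{if }\sqrt X\leq z\leq X,
\end{equation}
and
\begin{equation}\label{Jac}
S^-(X,z)=0\ \text{ if }z\geq C_2\sqrt X,\qquad S^-(X,z)>0\ \text{ if }z\leq c_2\sqrt X.
\end{equation}
\end{theorem}

In each display the first assertion is new. The second follows from known results and shows that the first is optimal up to the value of the constant.

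\section{Bounds on measures involving the primes}\label{bounds}

We begin by assigning sizes to the primes.

\begin{lemma}\label{sizes}
There are a constant $x_0$, a non-decreasing function $y(x)$ on $[x_0,\infty)$ and probability measures $\nu_p$ supported on $0\leq v\leq\log p$, with $\nu_p=\delta$ for $p<x_0$, such that
\[
1<y(x)<\log x,\qquad y(x)=\left(1+O(\log^{-12}x)\right)\log x,
\]
and, for $x_0\leq x<x'\leq\infty$,
\begin{equation}\label{fill}
\sum_{x\leq p<x'}g(p)\nu_p=\tau*(v^{-1}-v^{-13})\one_{y(x)<v\leq y(x')}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\log y+y^{-12}/12$ has derivative $y^{-1}-y^{-13}$, so it increases on $[1,\infty)$. For large $x$, let $y(x)$ be the point at which it equals $\sum_{p<x}g(p)-c_g$. The estimates for $y(x)$ follow from \eqref{density}.

If $p\geq x_0$ and $g(p)>0$, let $g(p)\nu_p$ be the restriction of $\tau*(v^{-1}-v^{-13})$ to $y(p)<v\leq\lim_{x\downarrow p}y(x)$. Then $\nu_p$ has mass $1$, and the right endpoint is at most $\log p$. For the other primes put $\nu_p=\delta$. The intervals are consecutive, which gives \eqref{fill}.
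\end{proof}

We may assume that $g(p)p^{1/3}\leq1/2$ for $p\geq x_0$. Put $\nu_1=\delta$ and $\nu_{mn}=\nu_m*\nu_n$. For a set $\mathcal P$ of primes, expanding the Euler product gives
\begin{equation}\label{euler}
\Pi_{\mathcal P}:=\sum_{p|n\Rightarrow p\in\mathcal P}g(n)\nu_n=\exp\Big(\sum_{p\in\mathcal P}g(p)\nu_p+\pi_{\mathcal P}\Big),\qquad\pi_{\mathcal P}=\sum_{p\in\mathcal P}\sum_{k\geq2}\frac{g(p)^k\nu_{p^k}}{k}.
\end{equation}
Each prime contributes $O(p^{-4/3})$ to $[\pi_{\mathcal P}]_3$. For $Y\geq1$, define
\[
E(Y)=\exp\left(\tau*v^{-13}\one_{v>Y}\right),\qquad K=\exp\left(\tau*\frac{1-e^{-v}}{v}\one_{v>0}\right).
\]
The measure $E(Y)$ accounts for the invisible factors of size greater than $Y$, and $K$ is our continuous model. The Laplace transform of $(1-e^{-v})/v$ is $\log(1+1/s)$, so that
\begin{equation}\label{K}
K_+=\delta+\one_{v>0},\qquad K_-=\delta-e^{-v}\one_{v>0}.
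\end{equation}
The next lemma is the source of all our exact identities.

\begin{lemma}\label{clean}
Let $Z\geq3$ and $1\leq Y\leq Z$. Let $I$ be a set of primes $p\leq e^{2Z}$ with $\sum_{p\in I}g(p)\leq1$, let $\mathcal P$ be its complement, and put $Q=E(Y)*\Pi_{\mathcal P}$.

$\mathbf{a)}$ We have $Q=K*W$, where $W=\exp(\vartheta)$ and $[\vartheta]_Z\ll1$. In particular, $\sup|\phi*Q|\ll\sup|\phi|+\ms{|\phi|}$ for every function $\phi$.

$\mathbf{b)}$ Let $T\geq0$ and $|\phi|\leq\eta e^{-v/Z}$. Then there is a function $\phi'$ with $\ms{\phi'}=\ms\phi$ such that
\begin{equation}\label{flat}
|\phi'-\phi|\ll\eta Ze^{-v/Z}\one_{v\geq T-1},\qquad(\phi'*Q)(v,i)=\tfrac12\ms\phi\ms W\quad\text{for }v\geq T,\ i\in\{0,1\}.
\end{equation}
The implied constants depend only on $g$.
\end{lemma}

\begin{proof}
By \eqref{fill} and \eqref{euler}, the factorization holds with
\[
\vartheta=\tau*k+\sum_{p<x_0}g(p)\delta-\sum_{p\in I}g(p)\nu_p+\pi_{\mathcal P},
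\]
where
\[
k(v)=(v^{-1}-v^{-13})\one_{v>y(x_0)}+v^{-13}\one_{v>Y}-\frac{1-e^{-v}}v\one_{v>0}.
\]
The function $k$ is bounded, and it equals $e^{-v}/v-v^{-13}\one_{v\leq Y}$ for $v>y(x_0)$. Hence $[k]_Z\ll1$. As $[\nu_p]_Z\leq e^2$ for $p\in I$, we get $[\vartheta]_Z\ll1$. The rest of $\mathbf{a)}$ follows from \eqref{K}.

For $\mathbf{b)}$, let $\psi=\phi*W$, so that $|\psi|\ll\eta e^{-v/Z}$. Define $\psi'$ by $\psi'_\pm=\psi_\pm\one_{v<T}+c_\pm\one_{T-1\leq v<T}$, where
\[
c_+=\int_T^\infty\psi_+(v)\,dv,\qquad c_-=-\frac1{1-e^{-1}}\int_{-\infty}^T\psi_-(v)e^{v-T}\,dv.
\]
Then $c_\pm\ll\eta Ze^{-T/Z}$, and we have $\int\psi'_+=\ms\psi$ and $\int\psi'_-(v)e^v\,dv=0$. By \eqref{K}, it follows that $\psi'_+*K_+=\ms\psi$ and $\psi'_-*K_-=0$ on $v\geq T$. Thus $\psi'*K=\frac12\ms\phi\ms W$ there. The function $\phi'=\psi'*\exp(-\vartheta)$ has the required properties, because $\phi'*Q=\psi'*K$ and $\phi'-\phi=(\psi'-\psi)*\exp(-\vartheta)$.
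\end{proof}

The correction $\phi'-\phi$ may be negative. We shall absorb such terms into the slowly decaying tail of $E(Y)$. Let $U_R$ be the function of mass $1$ that equals $1/(4R)$ for $-3R\leq v\leq-R$, on both parities, and vanishes elsewhere.

\begin{lemma}\label{dominate}
Let $R\geq2Y\geq2$. The measure $E(Y)-\delta$ has a density which is $O(v^{-13}\one_{v>Y})$. If $\phi$ vanishes for $v<-R$ and $\nu$ is a probability measure supported on $0\leq v\leq R$, then
\[
|\phi|*E(Y)\ll R^{13}\|\phi\|_R\cdot U_R*E(Y)*\nu
\]
at every point of $\Gamma$. The implied constants are absolute.
\end{lemma}

\begin{proof}
If $k$ positive numbers add up to $v$, one of them is at least $v/k$. Hence the $k$-fold convolution of $v^{-13}\one_{v>Y}$ is at most $k^{14}v^{-13}\one_{v>Y}$, and the first claim follows on dividing by $k!$ and summing.

For the second, we may assume that $v\geq-R$. We have
\[
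(|\phi|*E(Y))(v,i)\ll\|\phi\|_R\left(\frac{R}{v+3R}\right)^{13}.
\]
This is clear if $v\leq2R$. If $v>2R$, the sizes $t\leq v/2$ in $E(Y)$ contribute $O(\|\phi\|_Re^{-v/(2R)})$, and the others contribute $O(\|\phi\|_RRv^{-13})$.

In the other direction, $E(Y)\geq\tau*v^{-13}\one_{v>Y}$, so that for $w\geq-2R$ and either parity,
\[
(U_R*E(Y))(w,i)\geq\frac1{4R}\int_{w+5R/2}^{w+3R}t^{-13}\,dt\geq\frac18(w+3R)^{-13}.
\]
Convolution with $\nu$ averages this over $v-R\leq w\leq v$, and the lemma follows.
\end{proof}

\section{An iterated correction of the parity}\label{construction}

Let $Z_0$ be a large constant, and put $Z_{j+1}=Z_j\log^2Z_j$ and $\rho_j=Z_j^{-2}$. In this section, implied constants are independent of $Z_0$ and $j$, and $o(1)$ tends to $0$ uniformly in $j$ as $Z_0\to\infty$. Thus $Z_{j+k}=Z_j^{1+o(1)}$ for bounded $k$.

For $j\geq1$, choose a set $I_j$ of primes in $(e^{Z_j},e^{2Z_j}]$ and define $Y_j$, starting from $Y_0=Z_0$, so that
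\[
\kappa_j:=\sum_{p\in I_j}g(p)\asymp\begin{cases}Z_j^{-5}&\text{if $j$ is odd},\\ Z_j^{-9}&\text{if $j$ is even},\end{cases}
\qquad Y_j=\begin{cases}Y_{j-1}&\text{if $j$ is odd},\\ Z_{j-1}&\text{if $j$ is even}.\end{cases}
\]
Such sets exist by \eqref{density}. They are disjoint and $\sum_j\kappa_j\leq1$. Note also that $Y_j=Z_j^{1+o(1)}$, and that $Y_j\leq Z_{j-1}$ for $j\geq1$.

Let $\N_j$ be the set of positive integers with no prime factor in $I_1\cup\dots\cup I_j$, and put
\[
\Pi_j=\sum_{n\in\N_j}g(n)\nu_n,\qquad E_j=E(Y_j),\qquad Q_j=E_j*\Pi_j=K*W_j.
\]
For $j\geq1$, put $\Lambda_j=\Pi_{I_j}$ and $B_j=\exp(\tau*v^{-13}\one_{Y_{j-1}<v\leq Y_j})$. Then
\begin{equation}\label{steps}
\Pi_{j-1}=\Lambda_j*\Pi_j,\qquad E_{j-1}=B_j*E_j,\qquad[\Lambda_j-\delta]_{Z_j}\ll\kappa_j,\qquad[B_j]_{Z_{j-1}}\ll1.
\end{equation}
At stage $j$ we use Lemma \ref{clean} $\mathbf{b)}$ in two ways. We denote its output by
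\begin{align*}
\phi^\sharp&\quad\text{when }(Q,Z,T)=(Q_j,Z_j,0),\\
\phi^\flat&\quad\text{when }(Q,Z,T)=(E_j*\Pi_{j-1},Z_{j-1},Z_j).
\end{align*}
In the second case, $Q=\Lambda_j*Q_j$ and $W=\Lambda_j*W_j$.

Let $u_j=U_{Z_{j+2}}$, and let $\chi_j$ be the uniform probability density on $[-2Z_{j+1},-Z_{j+1}]\times\{0\}$. We construct functions
\begin{equation}\label{G}
G_j=(\Theta_j+\eps_j)*E_j,\qquad\Theta_j=\Phi_j+\rho_ju_j.
\end{equation}
Here $\Phi_j$ is the main part and has parity $0$, while $\rho_ju_j$ is a reserve of both parities and $\eps_j$ is an error.

We start from $\Phi_0=\chi_0$ and $\eps_0=\Theta_0^\sharp-\Theta_0$. For $j\geq1$, set
\[
N_j=\Theta_{j-1}*(B_j-\delta),\qquad\sigma_j=N_j+\eps_{j-1}*B_j,\qquad m_j=\ms{\sigma_j*\Lambda_j}.
\]
Thus $G_{j-1}=(\Theta_{j-1}+\sigma_j)*E_j$, and $\sigma_j$ is the part that we wish to remove. Define
\begin{align*}
M_j&=\sigma_j^\flat*\Lambda_j-m_j\chi_j^\sharp,\\
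\Delta_j&=(\rho_{j-1}-\rho_j)\chi_j+\rho_ju_j-\rho_{j-1}u_{j-1},\\
\Phi_j&=\Phi_{j-1}+(\rho_{j-1}-\rho_j+m_j)\chi_j,\\
\eps_j&=\sigma_j-\sigma_j^\flat*\Lambda_j+m_j(\chi_j^\sharp-\chi_j)+(\Delta_j^\sharp-\Delta_j).
\end{align*}
Since $\Theta_j=\Theta_{j-1}+\Delta_j+m_j\chi_j$, these definitions give
\begin{equation}\label{recursion}
G_j=G_{j-1}+(\Delta_j^\sharp-M_j)*E_j,\qquad\ms{\Delta_j^\sharp}=\ms{M_j}=0.
\end{equation}
Finally, given $J\geq1$, we attach to each positive integer $n$ the function
\[
\mathbf a(n)=g(n)\nu_n*G_0+\sum_{j=1}^J\mathbf b_j(n),
\]
where
\[
\mathbf b_j(n)=\begin{cases}
g(n)\,\nu_n*(\Delta_j^\sharp-M_j)*E_j&\text{if }n\in\N_j,\\
\kappa_j^{-1}g(n)\,\nu_r*M_j*E_j&\text{if }n=pr\text{ with }p\in I_j,\ r\in\N_j,\\
0&\text{otherwise}.
\end{cases}
\]
In other words, the mass $M_j*E_j$ is taken from $r$ and shared among the integers $pr$ with $p\in I_j$.

The next three lemmas hold once $Z_0$ is large enough. We prove them in \S\ref{serror}, \S\ref{ssign} and \S\ref{ssums}. The first also shows that the recursion is well defined.

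\begin{lemma}\label{error}
For $j\geq0$, the function $\eps_j$ vanishes for $v<-Z_{j+2}$, and $\|\eps_j\|_{Z_j}\leq\kappa_{j+1}Z_j^{-16}$. For $j\geq1$, we have $|m_j|\leq Z_j^{-23/2}$. In particular,
\begin{equation}\label{Phi}
\Phi_j=\chi_0+\sum_{k=1}^j\beta_k\chi_k\quad\text{with}\quad0\leq\beta_k\leq2\rho_{k-1}.
\end{equation}
\end{lemma}

\begin{lemma}\label{sign}
For $j\geq0$, we have
\begin{equation}\label{reserve}
|\eps_j|*E_j\leq\tfrac12\rho_ju_j*E_j.
\end{equation}
Every function $\mathbf a(n)$ is non-negative, and $\mathbf a(n)=g(n)\nu_n*G_J$ for $n\in\N_J$.
\end{lemma}

\begin{lemma}\label{sums}
Let $\mathfrak c=\frac12\ms{\Theta_0}\ms{W_0}$, so that $\mathfrak c\asymp1$. For every $d\geq1$, the function $\sum_{d|n}\mathbf a(n)$ is $O(g(d))$, uniformly in $J$, and it equals $\mathfrak c\,g(d)$ at all points of size $v\geq\log d$.
\end{lemma}

\subsection{The error $\eps_j$}\label{serror}

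Call a function \emph{negligible} at stage $j$ if it vanishes for $v<-1$ and its norm $\|\cdot\|_{Z_j}$ is $O(Z_j^{-30})$.

Suppose that $|\phi|\leq1$ and that $\phi$ vanishes for $v>-Z_{j+1}$. Then we may take $\eta=\exp(-\log^2Z_j)$ in \eqref{flat}, so $\phi^\sharp-\phi$ is negligible. This applies to $\chi_j$, to $\Delta_j$ and, at stage $0$, to $\Theta_0$.

Similarly, if $\|\phi\|_{Z_{j-1}}\leq1$, then $\phi^\flat-\phi$ is negligible, since \eqref{flat} gives
\[
\|\phi^\flat-\phi\|_{Z_j}\ll Z_{j-1}\sup_{v\geq Z_j-1}e^{v/Z_j-v/Z_{j-1}}\ll Z_{j-1}\exp(-\log^2Z_{j-1}).
\]

\begin{proofof}{Lemma \ref{error}}
The case $j=0$ holds because $\eps_0$ is negligible. Let $j\geq1$ and assume the lemma for smaller indices. By \eqref{Phi}, the function $\Theta_{j-1}$ is non-negative, has mass at most $2$ and is supported on $-3Z_{j+1}\leq v\leq0$.

If $j$ is odd, then $B_j=\delta$ and $\sigma_j=\eps_{j-1}$. If $j$ is even, let $b=\tau*v^{-13}\one_{Y_{j-1}<v\leq Y_j}$ and write $B_j-\delta=b*\sum_{k\geq1}b^{*(k-1)}/k!$. This shows that $\|B_j-\delta\|_{Z_{j-1}}\ll Y_{j-1}^{-13}$. The same bound holds for $N_j$, as $\Theta_{j-1}$ is supported on $v\leq0$. Together with the bound for $\eps_{j-1}$, we obtain
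\begin{equation}\label{sigma}
\|\sigma_j\|_{Z_{j-1}}\leq\begin{cases}Z_j^{-21+o(1)}&\text{if $j$ is odd},\\ Z_j^{-13+o(1)}&\text{if $j$ is even}.\end{cases}
\end{equation}
Since $\sigma_j$ vanishes for $v<-3Z_{j+1}$, it follows that
\begin{equation}\label{mass}
|m_j|\ll\ms{|\sigma_j|}\leq Z_j^{-12+o(1)}.
\end{equation}
This proves the bound for $m_j$, and hence \eqref{Phi}.

Now $\eps_j$ is the sum of $-\sigma_j*(\Lambda_j-\delta)$ and a negligible function. It therefore vanishes for $v<-3Z_{j+1}$, and in particular for $v<-Z_{j+2}$. By \eqref{steps} and \eqref{sigma}, its norm $\|\eps_j\|_{Z_j}$ is at most $Z_j^{-26+o(1)}$ for odd $j$, and at most $Z_j^{-22+o(1)}$ for even $j$. In these two cases, $\kappa_{j+1}Z_j^{-16}$ equals $Z_j^{-25+o(1)}$ and $Z_j^{-21+o(1)}$, respectively. This completes the induction.
\end{proofof}

\subsection{The sign of $\mathbf a(n)$ and choice of parameters}\label{ssign}

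\begin{proofof}{Lemma \ref{sign}}
Apply Lemma \ref{dominate} to $\eps_j$, with $R=Z_{j+2}$ and $\nu=\delta$. As $R^{13}\|\eps_j\|_R\leq Z_j^{-3+o(1)}$, we obtain \eqref{reserve}. Hence
\begin{equation}\label{Gpos}
G_j\geq\left(\Phi_j+\tfrac12\rho_ju_j\right)*E_j\geq0.
\end{equation}
If $n\in\N_J$, then \eqref{recursion} gives $\mathbf a(n)=g(n)\nu_n*G_J$. Otherwise, $n\in\N_{j-1}\setminus\N_j$ for some $j\leq J$, and $\mathbf b_k(n)=0$ for all $k>j$. In that case $\mathbf a(n)=g(n)\nu_n*G_{j-1}+\mathbf b_j(n)$. It only remains to treat $n=pr$ with $p\in I_j$ and $r\in\N_j$, and for this it suffices to show that
\begin{equation}\label{goal}
G_{j-1}*\nu_p+\kappa_j^{-1}M_j*E_j\geq0.
\end{equation}

Put $\Psi=\rho_{j-1}u_{j-1}*E_j*\nu_p$. By \eqref{Gpos} and the inequality $E_{j-1}\geq E_j$, the first term of \eqref{goal} is at least $\Psi/2$. For the second, write $M_j=N_j*\Lambda_j-m_j\chi_j+h_j$, where
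\[
h_j=\eps_{j-1}*B_j*\Lambda_j+(\sigma_j^\flat-\sigma_j)*\Lambda_j-m_j(\chi_j^\sharp-\chi_j).
\]
The part $N_j*\Lambda_j$ is non-negative. Next, $\nu_p$ is supported on $0\leq v\leq2Z_j\leq Z_{j+1}$, so that $\chi_j\leq4u_{j-1}*\nu_p$. As $|m_j|/\kappa_j\ll Z_j^{-5/2}$, we get
\[
\kappa_j^{-1}|m_j|\,\chi_j*E_j\leq\Psi/4.
\]
Finally, by \S\ref{serror} and \eqref{steps}, the function $h_j$ vanishes for $v<-Z_{j+1}$ and satisfies $\|h_j\|_{Z_j}\ll\kappa_jZ_{j-1}^{-16}$. Lemma \ref{dominate}, with $R=Z_{j+1}$ and $\nu=\nu_p$, gives
\[
\kappa_j^{-1}|h_j|*E_j\leq Z_j^{-3+o(1)}\,u_{j-1}*E_j*\nu_p\leq\Psi/4.
\]
These bounds prove \eqref{goal}.
\end{proofof}

\begin{remark}
This proof explains why the parameters alternate. An error is magnified by $1/\kappa_j$ when it is moved, and it leaves behind a new error that is smaller by a factor $\kappa_j$. At an even stage we move the non-negative function $N_j$, and $\kappa_j$ is taken very small. At the next stage we move only the signed error left behind, and a larger $\kappa_{j+1}$ keeps it within the reserve.
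\end{remark}

\subsection{The sums over multiples of $d$}\label{ssums}

\begin{proofof}{Lemma \ref{sums}}
All the series below converge absolutely at each point, because $\Pi_0$ is locally finite. First,
\[
\sum_{d|n}g(n)\nu_n*G_0=g(d)\,\nu_d*\Theta_0^\sharp*Q_0.
\]
By \eqref{flat}, we have $\Theta_0^\sharp*Q_0=\mathfrak c$ on $v\geq0$. Since $\nu_d$ is supported on $v\leq\log d$, the above sum equals $\mathfrak c\,g(d)$ on $v\geq\log d$.

Next, as $\sum_{p\in I_j}g(p)=\kappa_j$, the terms involving $M_j$ cancel when $d\in\N_j$, and we find that
\begin{equation}\label{bsum}
\sum_{d|n}\mathbf b_j(n)=\begin{cases}
g(d)\,\nu_d*\Delta_j^\sharp*Q_j&\text{if }d\in\N_j,\\
\kappa_j^{-1}g(d)\,\nu_{d'}*M_j*Q_j&\text{if }d=pd'\text{ with }p\in I_j,\ d'\in\N_j,\\
0&\text{otherwise}.
\end{cases}
\end{equation}
Since $\ms{\Delta_j}=0$, the function $\Delta_j^\sharp*Q_j$ vanishes on $v\geq0$. On $v\geq Z_j$, we have by \eqref{flat}
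\[
M_j*Q_j=\tfrac12\ms{\sigma_j}\ms{\Lambda_j*W_j}-\tfrac12m_j\ms{W_j}=0.
\]
In the second case of \eqref{bsum}, $\log d'<\log d-Z_j$. Hence \eqref{bsum} vanishes on $v\geq\log d$ in every case.

For the uniform bound we use Lemma \ref{clean} $\mathbf{a)}$. Together with \eqref{sigma} and \eqref{mass}, it gives
\[
\Theta_0^\sharp*Q_0\ll1,\qquad\Delta_j^\sharp*Q_j\ll\rho_{j-1},\qquad\kappa_j^{-1}M_j*Q_j\ll\kappa_j^{-1}Z_j^{-11}\ll\rho_j.
\]
The last two bounds are summable over $j$.
\end{proofof}

\section{Main term and conclusion}\label{conclusion}

We now fix $Z_0$ in terms of $g$. Let $L=\log D$, and let $J$ be the least index with $Z_J\geq\sqrt L$. For $i\in\{0,1\}$, put
\begin{equation}\label{weights}
a_n=\mathfrak c^{-1}\,\mathbf a(n)(L,i).
\end{equation}
By Lemmas \ref{sign} and \ref{sums}, these weights are non-negative and satisfy \eqref{exact}. To obtain a finitely supported sequence $\A^{(i)}$, move the weight of each $n$ to $\prod_{p|n,\,p\leq D}p$. This preserves \eqref{exact}, as well as the sifted sums for $z\leq D$.

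\begin{proofof}{Theorem \ref{main}}
Let $s=L/\log z$. If $\log z<L^{2/3}$, the fundamental lemma \cite[Cor.~6.10]{FI} states that every sequence with vanishing remainders up to $D$ has sifted sum $V(z)(1+O(e^{-s}))$. As $s>L^{1/3}$, this proves \eqref{sifted}.

Assume then that $L^{2/3}\leq\log z\leq L$. Let $y=y(z)$, and let $\mathcal P$ be the set of primes $p\geq z$. Since $2Z_J<\log z$, every integer coprime to $P(z)$ lies in $\N_J$. Therefore
\begin{equation}\label{S}
\mathfrak c\,S(\A^{(i)},z)=(G_J*\Pi_{\mathcal P})(L,i).
\end{equation}
By \eqref{fill} and \eqref{euler}, we have $\Pi_{\mathcal P}=(\delta+H)*\exp(\zeta)$, where
\[
\delta+H=\exp(\tau*v^{-1}\one_{v>y}),\qquad\zeta=\pi_{\mathcal P}-\tau*v^{-13}\one_{v>y},\qquad\ms{|\zeta|}\ll y^{-12}.
\]
Multiplication by $v$ is a derivation for convolution, so $vH=(\tau*\one_{v>y})*(\delta+H)$. After scaling by $y$, this is the integrated form of the equations that define $F_0$ and $F_1$. Hence
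\[
H(v,i)=\frac{F_i(v/y)}{2e^\gamma y}\ \text{ for }v>y,\qquad H(v,i)=0\ \text{ otherwise}.
\]

By \eqref{G}, \eqref{Phi}, \eqref{reserve} and the first part of Lemma \ref{dominate}, the function $G_J$ is $O(1)$ and satisfies
\[
G_J(L,i)\ll L^{-13},\qquad\ms{|G_J-\Phi_J|}\ll\rho_J+Y_J^{-12}\ll\frac1L.
\]
In particular $G_J*(\delta+H)\ll1$, so dropping the factor $\exp(\zeta)$ changes \eqref{S} by $O(y^{-12})$. As $y<L$ and $\Phi_J$ is supported on $v<0$ with parity $0$, we obtain
\[
\mathfrak c\,S(\A^{(i)},z)=\frac1{2e^\gamma y}\int\Phi_J(v,0)\,F_i\left(\frac{L-v}y\right)dv+O\left(\frac1{yL}\right).
\]
By \eqref{lip} and Lemma \ref{sizes}, $F_i((L-v)/y)=F_i(s)+O(|v|/L+y^{-12})$. By \eqref{Phi},
\[
\int|v|\,\Phi_J(v,0)\,dv\ll Z_1+\sum_{k\geq1}\rho_{k-1}Z_{k+1}\ll1.
\]
Moreover, \eqref{recursion} gives $\ms{G_J}=\ms{G_0}$, so that $\ms{\Phi_J}=\ms{G_0}+O(1/L)$. Thus
\begin{equation}\label{almost}
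\mathfrak c\,S(\A^{(i)},z)=\frac{\ms{G_0}}{2e^\gamma y}\left(F_i(s)+O\left(\frac1L\right)\right).
\end{equation}

To evaluate $\mathfrak c$, split the primes at $z$. This gives $W_0=E_0*\Pi_{\{p<z\}}*\exp(\zeta+\tau*k_y)$, where
\[
k_y(v)=v^{-1}\one_{v>y}-\frac{1-e^{-v}}v\one_{v>0},\qquad\int k_y(v)\,dv=-\log y-\gamma.
\]
On taking total masses, and since $\ms{G_0}=\ms{\Theta_0}\ms{E_0}$, we find that
\[
\mathfrak c=\frac{\ms{G_0}}{2e^\gamma yV(z)}\left(1+O(y^{-12})\right).
\]
Combined with \eqref{almost}, this proves \eqref{sifted}.

It remains to construct a sequence with no survivor. Take $i=0$ and $z=C\sqrt D$, where $\log C\geq2Z_1+1$ and $D$ is large in terms of $C$. The implied constants below do not depend on $C$. Since $F_0(s)=0$, we have $S(\A^{(0)},z)\ll L^{-2}$.

Let $\Sigma$ be the sum of the weights $a_{pq}$ over the pairs with $D^{1/3}\leq p<q<z$ and $pq>D$. For any $p,q\in[D^{1/3},z)$, Lemma \ref{sign} and \eqref{Gpos} give
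\[
\mathfrak c\,a_{pq}\geq g(p)g(q)\,(\chi_0*\nu_p*\nu_q)(L,0),
\]
and the right side vanishes unless $pq>D$. By \eqref{fill}, the sum of the right side over all ordered pairs is
\[
\frac1{Z_1}\int_{L+Z_1}^{L+2Z_1}\int_{t-y}^{y}(v^{-1}-v^{-13})\left((t-v)^{-1}-(t-v)^{-13}\right)dv\,dt\geq\frac{\log C}{L^2},
\]
because $2y\geq L+2\log C-1$. The terms with $p=q$ contribute $O(D^{-1/3})$. Hence $\Sigma\gg L^{-2}\log C$, and we can fix $C$ so that $\Sigma\geq S(\A^{(0)},z)$.

Move the weight of each $n$ to $(n,P(z))$, and keep the same notation. This does not decrease $\Sigma$, and now $a_1=S(\A^{(0)},z)=\theta\Sigma$ for some $0\leq\theta\leq1$. For each pair counted in $\Sigma$, subtract $\theta a_{pq}$ from the weights of $1$ and $pq$, and add it to the weights of $p$ and $q$. The weight of $1$ becomes zero. The only sums $A_d$ that change are those with $d=pq>D$, and they decrease. Thus \eqref{exact} holds for $d|P(z)$.

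Finally, multiply each $n$ by a random square-free integer that contains each prime $p\in[z,D]$ independently with probability $g(p)$, and average. The resulting sequence satisfies \eqref{exact} for all square-free $d$, and $S(\A,z)=0$.
\end{proofof}

\section{On the Brun--Titchmarsh and Jacobsthal problems}\label{application}

From now on $g(d)=1/d$. Let $C_0\geq1$ be an admissible constant in \eqref{exact}, and put $D=C_0X$. If a sequence of Theorem \ref{main} is multiplied by $X$, it satisfies \eqref{bounded}. Indeed, its remainders vanish for $d\leq D$, while for $d>D$ both $A_d$ and $X/d$ lie in $[0,1]$.

\begin{proofof}{Theorem \ref{limits}}
Let $\sqrt X\leq z\leq X$. Since $F_1(s)=2e^\gamma/s$ on $[1,3]$, the estimate \eqref{sifted} and Mertens' theorem give
\[
S^+(X,z)\geq\frac{2X}{\log X}-O\left(\frac X{\log^2X}\right).
\]
This is the first inequality in \eqref{BT}. The last sequence of Theorem \ref{main} gives the first assertion of \eqref{Jac}, with $C_2=C\sqrt{C_0}$.

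For the second inequality in \eqref{BT}, let $\xi=\sqrt X$ and use the Barban--Vehov weights $\lambda_d=\mu(d)\log(\xi/d)$, $d\leq\xi$. Zuniga Alterman \cite[Thm.~1]{ZA} proved that
\[
\sum_{d,e\leq\xi}\frac{\lambda_d\lambda_e}{[d,e]}=\log\xi-\mathfrak s_1+O\left(\frac1{\log\xi}\right),\qquad\mathfrak s_1=0.6073\ldots.
\]
We also have $\sum_d|\lambda_d|\sim6\xi/\pi^2$, and $\sum_{d|n}\lambda_d=\log\xi$ whenever $(n,P(z))=1$. Under \eqref{bounded}, it follows that
\[
S(\A,z)\leq\frac1{\log^2\xi}\sum_{d,e\leq\xi}\lambda_d\lambda_eA_{[d,e]}\leq\frac{2X}{\log X+2\mathfrak s_1-72/\pi^4+o(1)},
\]
where $o(1)$ refers to $X\to\infty$. Here $2\mathfrak s_1-72/\pi^4>0.47$.

For the second assertion of \eqref{Jac}, we use Iwaniec's estimates \cite{Iw71,Iw78}. If $z^2\leq X\leq z^3$, Rosser's lower bound weights $\lambda_d^-$ of level $X$ satisfy
\[
\sum_{d|P(z)}\frac{\lambda^-_d}d\geq V(z)\left(F_0\left(\frac{\log X}{\log z}\right)-O\left(\frac1{\log X}\right)\right),\qquad\sum_{d|P(z)}|\lambda_d^-|\ll\frac X{\log^2X}.
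\]
At $z=c_2\sqrt X$, the value of $F_0$ is $\gg\log(1/c_2)/\log X$. Hence $S^-(X,z)>0$ if $c_2$ is small enough, and the same holds for all smaller $z$.
\end{proofof}

\begin{remark}
Selberg \cite{Se72} also asked whether the best bounds for an interval can differ significantly from those of the general sieve problem. A recent preprint \cite{OAI} proves that, for large $z$, any $\lfloor z^2/\log^2z\rfloor$ consecutive integers include one coprime to $P(z)$. By \eqref{Jac}, the corresponding threshold under \eqref{bounded} has order exactly $z^2$. The two results together show that these thresholds have different orders of magnitude.
\end{remark}

\begin{remark}
Our sequences carry real weights, which is what the study of sieve weights requires. We do not claim that they can be replaced by sets of $X$ integers. The constants $C_1$ and $C_2$ are effectively computable but large, and we have not determined whether $2X/S^+(X,\sqrt X)-\log X$ tends to a limit.
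\end{remark}

\begin{thebibliography}{99}

\bibitem{Ar} R. Arratia, \emph{On the amount of dependence in the prime factorization of a uniform random integer}, in: Contemporary Combinatorics, Bolyai Soc. Math. Stud. 10 (2002), 29--91.

\bibitem{Fo} K. Ford, \emph{On Bombieri's asymptotic sieve}, Trans. Amer. Math. Soc. 357 (2005), 1663--1674.

\bibitem{FM} K. Ford and J. Maynard, \emph{On the theory of prime producing sieves}, arXiv:2407.14368.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. 57, 2010.

\bibitem{Gr} A. Granville, \emph{Sieving intervals and Siegel zeros}, arXiv:2010.01211.

\bibitem{Iw71} H. Iwaniec, \emph{On the error term in the linear sieve}, Acta Arith. 19 (1971), 1--30.

\bibitem{Iw78} H. Iwaniec, \emph{On the problem of Jacobsthal}, Demonstratio Math. 11 (1978), 225--231.

\bibitem{JR} W. B. Jurkat and H.-E. Richert, \emph{An improvement of Selberg's sieve method I}, Acta Arith. 11 (1965), 217--240.

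\bibitem{LR} J. H. van Lint and H.-E. Richert, \emph{On primes in arithmetic progressions}, Acta Arith. 11 (1965), 209--216.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{The large sieve}, Mathematika 20 (1973), 119--134.

\bibitem{OAI} OpenAI, \emph{A quadratic bound for Jacobsthal's function}, preprint, September 2026, github.com/openai/math.

\bibitem{RS} O. Ramar\'e and J.-C. Schlage-Puchta, \emph{Improving on the Brun--Titchmarsh theorem}, Acta Arith. 131 (2008), 351--366.

\bibitem{Se72} A. Selberg, \emph{Remarks on sieves}, in: Proceedings of the 1972 Number Theory Conference, Univ. Colorado, Boulder, 205--216.

\bibitem{Se91} A. Selberg, \emph{Lectures on sieves}, in: Collected Papers, Vol. II, Springer, 1991.

\bibitem{ZA} S. Zuniga Alterman, \emph{On a logarithmic sum related to the Selberg sieve}, arXiv preprint, 2020.

\end{thebibliography}

\end{document}
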